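\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\dz}{\partial_z}
\newcommand{\db}{\partial_{\overline z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Inverse scattering at a fixed energy]
{Inverse scattering at a fixed energy for asymptotically hyperbolic
surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an orientable asymptotically hyperbolic surface is
determined up to isometry by its scattering matrix at any one energy
above $1/4$. On a known surface the same data determine a potential,
which in the interior only has to belong to $L^p$, $p>2$.
\end{abstract}

\maketitle

Let $\overline X$ be a compact connected orientable smooth surface with
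interior $X$ and boundary $\partial X\ne\emptyset$, and let $y$ be a
defining function of $\partial X$. A metric $g$ on $X$ is called
asymptotically hyperbolic if $y^2g$ extends to a smooth metric on
$\overline X$ and $|dy|_{y^2g}=1$ on $\partial X$. Such a metric is
complete and its curvature tends to $-1$ at infinity. We fix a metric
$h$ on $\partial X$ and normalize $y$ so that $y^2g$ induces $h$.

On this surface we study the Schr\"odinger equation at a fixed energy
$\lambda>\frac14$:
\begin{equation}\label{eq}
(-\Delta_g+V-\lambda)u=0\quad\mbox{in }X,\qquad
\lambda=s(1-s),\quad s=\tfrac12+ik,\quad k>0.
\end{equation}
The potential is a sum of two real functions,
\begin{equation}\label{pot}
V=V'+V'',\qquad V'\in yC^\infty(\overline X),\qquad
V''\in L^p_{\rm comp}(X),\quad p>2.
\end{equation}

Let $\mathcal A$ be the space of all $u\in H^2_{\rm loc}(X)$ which near
$\partial X$ have the form $u=y^{1-s}F+y^sG$ with $F,G$ smooth up to the
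boundary. We set $u^-=F|_{\partial X}$ and $u^+=G|_{\partial X}$.
Equation (\ref{eq}) has exactly one solution $u\in\mathcal A$ with
prescribed $u^-\in C^\infty(\partial X)$ (Proposition \ref{direct}
below), and the scattering matrix is the operator
$$
S_{g,V}(\lambda):\ u^-\longmapsto u^+ .
$$

The inverse scattering problem at a fixed energy asks whether this
single operator determines $(X,g)$, or determines $V$ when $(X,g)$ is
known. Joshi and S\'a Barreto \cite{JS} proved in all dimensions that,
outside a discrete set of energies, it determines the Taylor series at
$\partial X$ of the metric, or of the potential. S\'a Barreto \cite{SB}
recovered the whole manifold from the scattering matrices at all
energies; see also Isozaki and Kurylev \cite{IK}.

With one energy, the global results known to us need a special geometry
or a special energy. Guillarmou and S\'a Barreto \cite{GS} treated
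Einstein manifolds. Daud\'e, Kamran and Nicoleau \cite{DKN} treated
Liouville surfaces, on which the variables separate. Guillarmou and Tzou
\cite{GT} recovered a potential of order $y^2$ on a known surface at the
energy $\lambda=0$, where (\ref{eq}) is conformally equivalent to an
equation which is regular up to $\partial X$. For surfaces with
Euclidean ends we refer to Guillarmou, Salo and Tzou \cite{GST}. In the
Euclidean plane one energy and the Taylor series at infinity are not
enough, since Grinevich and Novikov \cite{GrN} found transparent
potentials in the Schwartz class.

Much more is known for bounded domains and compact surfaces. Bukhgeim
\cite{Bu} recovered a potential in a planar domain by means of solutions
with quadratic phases. Imanuvilov and Yamamoto \cite{IY} (see also
\cite{BIY}) extended this to $L^p$ with $p>2$, and the range $p>1$ was
recently reached by C\^arstea and Wang \cite{CW} and by Feizmohammadi
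\cite{F}. C\^arstea, Liimatainen and Tzou \cite{CLT} recovered a compact
surface together with a potential, up to the conformal gauge. These
results do not apply to (\ref{eq}). After a conformal change, the energy
becomes a potential which behaves like $-\lambda y^{-2}$. It is not
integrable, it has the same scaling as the Laplacian, and for
$\lambda>\frac14$ it is too large for Hardy's inequality.

We solve the problem in two dimensions, with no condition on the genus,
the number of ends or the geodesic flow.

\begin{theorem}\label{main}
Let $(X_j,g_j)$, $j=1,2$, be asymptotically hyperbolic surfaces as above
with the same boundary $(\partial X,h)$, and let $V_j$ satisfy
{\rm(\ref{pot})}. Suppose that
$S_{g_1,V_1}(\lambda)=S_{g_2,V_2}(\lambda)$ for one $\lambda>\frac14$.
Then there are a diffeomorphism $\kappa:\overline X_1\to\overline X_2$,
equal to the identity on $\partial X$, and a function
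$\omega\in C^\infty(\overline X_1)$, equal to zero on $\partial X$, such
that
\begin{equation}\label{gauge}
\kappa^*g_2=e^{2\omega}g_1,\qquad
V_1-\lambda=e^{2\omega}(V_2\circ\kappa-\lambda).
\end{equation}
In particular:
\newline
{\bf A)} If $V_1=0$ and $V_2=0$, then $\kappa$ is an isometry.
\newline
{\bf B)} If $(\overline X_1,g_1)=(\overline X_2,g_2)$, then $V_1=V_2$.
\end{theorem}

Conversely, (\ref{gauge}) carries the solutions of one equation to those
of the other and preserves $u^\pm$, so the conclusion cannot be
improved. We use the whole scattering matrix, whereas for Liouville
surfaces the reflection in one end suffices \cite{DKN}. Our method says
nothing about higher dimensions.

The idea which we take from \cite{IY} is to treat the center of
Bukhgeim's phase as a variable and to estimate oscillatory integrals in
$L^2$ with respect to it. This requires only square integrability of the
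potential. To obtain it, we multiply by a high power of a defining
function. Such a weight is strictly subharmonic on the logarithmic
scale, and H\"ormander's $L^2$ method \cite{H} then makes the singular
potential a small perturbation, uniformly for all holomorphic phases.
Weights of this kind were used by Mazzeo \cite{M} for unique
continuation at infinity. The resulting solutions grow like a power of
$1/y$. This is harmless, because the two equations agree to infinite
order at $\partial X$. The latter fact is a version of the theorem of
\cite{JS}, and we prove it in order to cover every energy and an unknown
pair $(g,V)$. The plan of finding the conformal structure by passing to
harmonic functions through exponentially growing solutions comes from
\cite{CLT}.

\medskip

{\bf Notations.} We extend $y^2g$ to a slightly larger open surface
$\widetilde X\supset\overline X$ and choose an orientation, so that
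$\widetilde X$ is an open Riemann surface. By the theorem of Gunning and
Narasimhan \cite{GuN}, it carries a holomorphic function $z=z_1+iz_2$
without critical points. The operators $\dz$, $\db$, $\nabla$,
$\Delta=4\dz\db$, the area element $dA$ and all function spaces refer to
the flat metric $|dz|^2$. The space $H^{-1}(X)$ is dual to $H^1_0(X)$.
For $v\in H^1_0(X)$ we have
$\|\nabla v\|_{L^2}=2\|\dz v\|_{L^2}=2\|\db v\|_{L^2}$. Equation
(\ref{eq}) takes the form
$$
Pu:=(-\Delta+q)u=0,\qquad q\,dA=(V-\lambda)\,dv_g,
$$
where $q=q'+q''$ with $q'\in y^{-2}C^\infty(\overline X)$ and
$q''\in L^p_{\rm comp}(X)$. Solutions are understood in
$H^2_{\rm loc}(X)$.

A function is {\it flat} if near $\partial X$ it is smooth up to the
boundary and vanishes there to infinite order. It is {\it tempered} if
it is smooth for small $y>0$ and each of its derivatives is bounded
there by a power of $1/y$. The product of a flat and a tempered function
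is flat.

By Borel's lemma, the arc length parameter on each component of
$(\partial X,h)$ extends to a function $x+iy$ which satisfies the
Cauchy--Riemann equation to infinite order on $\partial X$. Here $x$ is
defined modulo the length, and the component is oriented so that $y>0$
inside. Then $y$ is a normalized defining function, and we use it from
now on. The pair $(x,y)$ gives coordinates near a collar
$\mathcal U=\partial X\times[0,\delta]$, which we take disjoint from
$\supp V''$. They depend only on $h$ and on the conformal class of $g$.
In the collar,
\begin{equation}\label{collar}
Pu\,dA=Lu\,dx\,dy,\qquad
L=-\partial_x^2-\partial_y^2-\frac{\lambda}{y^2}+\frac{b(x,y)}{y}+E,
\end{equation}
where $b$ is smooth and $E$ is a symmetric second order operator in
divergence form with flat coefficients. We fix a smooth function
$\chi(y)$ supported in $[0,\delta)$ and equal to $1$ near $0$.

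Let $\rho$ solve $\Delta\rho=-1$ in $X$, $\rho|_{\partial X}=0$. By
Hopf's lemma $\rho$ is a defining function, and
\begin{equation}\label{sub}
\Delta(-\log\rho)=\rho^{-2}(|\nabla\rho|^2+\rho)\ge c\rho^{-2}
\quad\mbox{in }X,\qquad c>0.
\end{equation}
The letter $\varphi$ always denotes a real harmonic function in
$C^\infty(\overline X)$, and
$$
\|f\|_{n,\varphi}=\|\rho^ne^{-\varphi}f\|_{L^2(X)} .
$$

\medskip

We begin with two Carleman estimates.

\begin{proposition}\label{carleman}
There are constants $C$ and $N_0\ge1$, independent of $\varphi$, with
the following properties.
\newline
{\bf A)} If $n\ge1$ and $f\in H^1(X)$ is flat, then
\begin{equation}\label{C1}
n^{1/2}\|f\|_{-n-1,\varphi}+\|qf\|_{-n+1,\varphi}
\le C\|\db f\|_{-n,\varphi},
\end{equation}
and the same holds with $\dz$ in place of $\db$.
\newline
{\bf B)} If $N\ge N_0$ and $w\in H^2(X)$ is flat, then
\begin{equation}\label{C2}
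\|w\|_{-N-2,\varphi}+\|\nabla w\|_{-N-1,\varphi}
\le C\|Pw\|_{-N,\varphi}.
\end{equation}
\end{proposition}

{\bf Proof.} Put $\phi=-\varphi-n\log\rho$, $v=e^\phi f$,
$D=\db-\phi_{\overline z}$ and $D^*=-\dz-\phi_z$. Then $v$ is flat,
$Dv=e^\phi\db f$ and $[D^*,D]=\frac12\Delta\phi$. Integration by parts
and (\ref{sub}) give
$$
\|Dv\|_{L^2}^2=\|D^*v\|_{L^2}^2+\frac12\int_X|v|^2\Delta\phi\,dA
\ge\|D^*v\|_{L^2}^2+\frac{cn}2\|\rho^{-1}v\|_{L^2}^2 .
$$
This bounds the first term of (\ref{C1}). It also bounds
$\|q'f\|_{-n+1,\varphi}$, since $|q'|\le C\rho^{-2}$. Next,
$\db|v|^2=\overline v\,Dv-v\,\overline{D^*v}$, so that
$|\nabla|v||\le|Dv|+|D^*v|$. The H\"older and Sobolev inequalities yield
$$
\|q''f\|_{-n+1,\varphi}\le C\|q''\|_{L^p}\|v\|_{L^{2p/(p-2)}}
\le C\|\nabla|v|\|_{L^2}\le C\|Dv\|_{L^2}.
$$
Thus (\ref{C1}) holds. The estimate for $\dz$ follows by conjugation.

For B), apply A) to $w$ with $n=N+1$, and then to $\dz w$ and $\db w$
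with $n=N$:
$$
\|w\|_{-N-2,\varphi}+\|qw\|_{-N,\varphi}
\le C\|\nabla w\|_{-N-1,\varphi}
\le C'N^{-1/2}\|\Delta w\|_{-N,\varphi}.
$$
For large $N$ this implies
$\|\Delta w\|_{-N,\varphi}\le2\|Pw\|_{-N,\varphi}$, and (\ref{C2})
follows. $\blacksquare$

\medskip

Suppose that the equation $\db r=F$ has a solution with
$\|r\|_{n,\varphi}<\infty$. We denote by $\mathcal R_nF$ the solution of
least norm. It depends linearly on $F$. The operator
$\widetilde{\mathcal R}_n$ is defined in the same way for $\dz$. If
\begin{equation}\label{dual}
\Big|\int_XFf\,dA\Big|\le A\|\db f\|_{-n,-\varphi}
\qquad\forall f\in C_0^\infty(X),
\end{equation}
then, by the Riesz theorem, $\mathcal R_nF$ exists and
$\|\mathcal R_nF\|_{n,\varphi}\le A$. Hence (\ref{C1}) gives
\begin{equation}\label{R}
\|\mathcal R_nF\|_{n,\varphi}\le Cn^{-1/2}\|F\|_{n+1,\varphi},\qquad
\|\widetilde{\mathcal R}_{n+1}(qF)\|_{n+1,\varphi}\le C\|F\|_{n,\varphi},
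\end{equation}
with $C$ independent of $n$ and $\varphi$. Given a holomorphic function
$u_0$ in $X$ with $\|u_0\|_{N,\varphi}<\infty$, we form the series
\begin{equation}\label{series}
u=\sum_{j=0}^\infty\mathcal T^ju_0,\qquad
\mathcal TF=\tfrac14\mathcal R_N\widetilde{\mathcal R}_{N+1}(qF).
\end{equation}
It is a weighted form of the series used in \cite{Bu,GT2,IY}.

\begin{proposition}\label{cgo}
If $N_0$ is large enough, the following holds for all $N\ge N_0$ and all
$\varphi$.
\newline
{\bf A)} The series {\rm(\ref{series})} converges to a tempered solution
of $Pu=0$, and
$$
\|u-u_0\|_{N,\varphi}\le CN^{-1/2}\|u_0\|_{N,\varphi}
$$
with $C$ independent of $N$ and $\varphi$.
\newline
{\bf B)} Let $a,\Psi$ be holomorphic in $\widetilde X$,
$\varphi=\re\Psi$ and $u_0=ae^\Psi$. Then $u=e^\Psi(a+r)$, where
$\rho^{N+1}r\in H^1_0(X)$ and
$$
\|\rho^{N+1}r\|_{H^1(X)}\le
C(N)\|\rho^{N+1}qa\,e^{\Psi-\overline\Psi}\|_{H^{-1}(X)} .
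$$
\end{proposition}

{\bf Proof.} By (\ref{R}), the norm of $\mathcal T$ with respect to
$\|\cdot\|_{N,\varphi}$ is at most $CN^{-1/2}\le\frac12$. This gives the
convergence and the estimate in A). From $u=u_0+\mathcal Tu$ we obtain
\begin{equation}\label{dbu}
4\db u=\widetilde{\mathcal R}_{N+1}(qu).
\end{equation}
Hence $u\in H^1_{\rm loc}$, $\Delta u=qu\in L^2_{\rm loc}$ and
$u\in H^2_{\rm loc}$.

Every solution of $Pu=0$ satisfies, for $\tau\ge1$ and $j\ge0$,
\begin{equation}\label{interior}
\|1_{\mathcal U}\nabla^ju\|_{N+j,\tau\varphi}
\le C(j,N,\varphi)\,\tau^j\|u\|_{N,\tau\varphi}.
\end{equation}
Indeed, cover $\mathcal U\cap X$ with bounded overlap by discs of radius
$c\rho/\tau$. On the doubled discs $\rho$ and $e^{\tau\varphi}$ vary by
bounded factors. After rescaling to unit size, the potential has bounded
derivatives, and the interior elliptic estimate applies. By
(\ref{interior}) and the Sobolev embedding, $u$ is tempered.

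To prove B), let $f\in C_0^\infty(X)$. Since $\dz\overline\Psi=0$,
inequality (\ref{C1}) gives
$$
\|\rho^{-N-1}e^{\overline\Psi}f\|_{H^1}
\le C\|e^{\overline\Psi}\dz(\rho^{-N-1}f)\|_{L^2}
\le C(N)\|\dz f\|_{-N-1,-\varphi}.
$$
The criterion (\ref{dual}) for $\dz$ therefore shows that
$$
A:=\|\widetilde{\mathcal R}_{N+1}(qu_0)\|_{N+1,\varphi}
\le C(N)\|\rho^{N+1}qa\,e^{\Psi-\overline\Psi}\|_{H^{-1}} .
$$
We have $\|u-u_0\|_{N,\varphi}\le2\|\mathcal Tu_0\|_{N,\varphi}\le CA$.
Then $\|\db u\|_{N+1,\varphi}\le CA$ by (\ref{dbu}) and (\ref{R}). Thus
$v=\rho^{N+1}r$ satisfies $\|v/\rho\|_{L^2}+\|\db v\|_{L^2}\le C(N)A$.
The functions $v_\epsilon=(1-\chi(y/\epsilon))v$ belong to $H^1_0(X)$,
and $\db v_\epsilon\to\db v$ in $L^2$ as $\epsilon\to0$. Hence
$v\in H^1_0(X)$ and $\|v\|_{H^1}\le C(N)A$. $\blacksquare$

\medskip

For the direct problem we use the theorem of Mazzeo and Melrose, in the
version with a potential given in \cite{JS}.

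\begin{theorem}\label{MM} {\rm(\cite{MM,JS})}
Let $V'\in yC^\infty(\overline X)$ be real. For large $\re\mu$ the
operator $y^{-\mu}(-\Delta_g+V'-\mu(1-\mu))^{-1}$ maps smooth flat
functions continuously into $C^\infty(\overline X)$. It extends
meromorphically in $\mu$, with the same mapping property, to a
neighborhood of $\{\re\mu\ge\frac12\}$.
\end{theorem}

For $u,v\in\mathcal A$ we set
$$
[u,v]=(2s-1)\int_{\partial X}(u^+v^--u^-v^+)\,dx .
$$
We have $u=O(y^{1/2})$ and $Pu=O(y^{-1/2})$, and Green's formula gives
\begin{equation}\label{green}
\int_X(vPu-uPv)\,dA
=\lim_{\epsilon\to0}\int_{y=\epsilon}(v\partial_yu-u\partial_yv)\,dx
=[u,v].
\end{equation}

\begin{proposition}\label{direct}
{\bf A)} If $u\in\mathcal A$, $u^+=u^-=0$ and $Pu$ is flat, then $u$ is
flat.
\newline
{\bf B)} For every smooth flat $f$ and every
$f_0\in C^\infty(\partial X)$ there is exactly one $u\in\mathcal A$ with
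$Pu=f$ and $u^-=f_0$.
\newline
{\bf C)} There are $C$ and $M$ such that all solutions $u\in\mathcal A$
of $Pu=0$ satisfy $|u|\le Cy^{1/2}\|u^-\|_{C^M(\partial X)}$ in
$\mathcal U$.
\end{proposition}

{\bf Proof.} For $\mu\in\{s,1-s\}$ and smooth $F$ we have
\begin{equation}\label{indicial}
L(y^{\mu+j}F)=y^{\mu+j-2}\big(-j(2\mu-1+j)F+y\widetilde F\big)
\end{equation}
with smooth $\widetilde F$. The factor $j(2\mu-1+j)$ is nonzero for
$j\ge1$. Moreover, $c_1y^{ik}+c_2y^{-ik}\to0$ as $y\to0$ only if
$c_1=c_2=0$. Hence in A) the Taylor coefficients of $F$ and $G$ vanish
one order after another.

Let $u\in\mathcal A$, $Pu=0$ and $u^-=0$. Since $q$ is real and
$\overline s=1-s$, formula (\ref{green}) with $v=\overline u$ gives
$u^+=0$. So $u$ is flat, and $u=0$ by (\ref{C2}). This proves the
uniqueness in B). It applies also to $P'=-\Delta+q'$.

The family in Theorem \ref{MM} has no pole at $\mu=s$. Otherwise its
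leading Laurent coefficient would produce a nonzero solution of $P'u=0$
in $y^sC^\infty(\overline X)$. Thus $P'u=f$, $u^-=0$ has a solution
$u=R'f$. By means of a properly supported interior parametrix, $R'$
extends to a bounded operator from $L^2(\supp q'')$ to
$H^2_{\rm loc}(X)$ with values in $\{u\in\mathcal A:u^-=0\}$. The
operator $q''R'$ is compact on $L^2(\supp q'')$, and $I+q''R'$ is
injective by the uniqueness. Hence
$$
u=R'f-R'(I+q''R')^{-1}q''R'f
$$
solves the problem with $f_0=0$. The general case reduces to this one,
because (\ref{indicial}) and Borel's lemma give $F$ with
$F|_{\partial X}=f_0$ and $P(\chi y^{1-s}F)$ flat.

Finally, consider the triples
$(u,F,G)\in H^2_{\rm loc}(X)\times C^\infty(\mathcal U)^2$ with $Pu=0$
in $X$ and $u=y^{1-s}F+y^sG$ in $\mathcal U$. They form a Fr\'echet
space, which $(u,F,G)\mapsto F|_{\partial X}$ maps onto
$C^\infty(\partial X)$. The open mapping theorem and the uniqueness give
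C). $\blacksquare$

\medskip

{\bf Proof of Theorem \ref{main}.} Objects which belong to
$(X_j,g_j,V_j)$ carry the index $j$. We identify the two collars by the
coordinates $(x,y)$. In the common collar $\mathcal U$ the functions
$\rho_1,\rho_2,y$ are comparable, and so are the area elements
$dA_1,dA_2,dx\,dy$. We first compare the two equations at infinity.

\begin{proposition}\label{jets}
The coefficients of $L_1-L_2$ are flat.
\end{proposition}

{\bf Proof.} Otherwise $b_1-b_2=\beta(x)y^m+O(y^{m+1})$ with $m\ge0$ and
$\beta\not\equiv0$. Choose a real $\eta\in C^\infty(\partial X)$,
supported in a short arc, such that $\int\beta\eta^2dx\ne0$.

Let $\mathcal A_0$ be the space of smooth functions of $t>0$ which
decrease rapidly at infinity with all derivatives, and which near $t=0$
have the form $t^{1-s}F+t^sG$ with smooth $F,G$. The operator
$\mathcal B=-\partial_t^2+1-\lambda t^{-2}$ annihilates
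$$
\mathcal I_\pm(t)=\sqrt t\,I_{\pm ik}(t),\qquad
\mathcal K(t)=\sqrt t\,K_{ik}(t)=c_k(\mathcal I_--\mathcal I_+),
$$
where $I_\nu,K_\nu$ are the modified Bessel functions. The functions
$t^{-s}\mathcal I_+$ and $t^{s-1}\mathcal I_-$ are smooth at $0$. The
function $\mathcal K$ is real and belongs to $\mathcal A_0$.

For $f\in t^{-1}\mathcal A_0$ the equation $\mathcal BU=f$ has the
solution
\begin{align*}
U&=\mathcal K\int_0^t\mathcal I_+f+\mathcal I_+\int_t^\infty\mathcal Kf\\
&=\mathcal I_+\int_0^\infty\mathcal Kf
+c_k\Big(\mathcal I_-\int_0^t\mathcal I_+f
-\mathcal I_+\int_0^t\mathcal I_-f\Big).
\end{align*}
At infinity $\mathcal I_+=O(e^t)$ and $\mathcal K=O(e^{-t})$, so the
first line and the equation show that $U$ decreases rapidly with all
derivatives. The second line shows that $U$ has the required form at
$0$. Thus $U\in\mathcal A_0$.

In the variable $t=\tau y$,
$$
e^{-i\tau x}(L_1-E_1)e^{i\tau x}
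=\tau^2\mathcal B+\tau\big(t^{-1}b_1(x,t/\tau)-2i\partial_x\big)
-\partial_x^2 .
$$
We expand $b_1$ by Taylor's formula, start from $U_0=\eta(x)\mathcal K(t)$
and solve successively for the powers of $\tau$. For any $J$ this gives
$$
\widehat u=\chi(y)e^{i\tau x}\sum_{j=0}^J\tau^{-j}U_j(x,\tau y),\qquad
|L_1\widehat u|\le C\tau^{1-J}y^{-1/2}.
$$
Each $U_j$ is a finite sum of products of a smooth function of $x$,
supported in $\supp\eta$, and an element of $\mathcal A_0$. The terms
which contain $E_1$ or derivatives of $\chi$ are $O(\tau^{-l})$ for every
$l$. In the same way we construct $\widehat v$ for $L_2$, with
$e^{-i\tau x}$ in place of $e^{i\tau x}$.

Let $v_1,u_2\in\mathcal A$ solve $P_1v_1=0$ and $P_2u_2=0$ with
$v_1^-=\widehat v^{\,-}$ and $u_2^-=\widehat u^{\,-}$. By Proposition
\ref{direct} C) they are $O(\tau^{M+1}y^{1/2})$ in $\mathcal U$, where
$M$ does not depend on $J$. Since the scattering matrices agree,
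$u_2^\pm$ are also the boundary coefficients of a solution on $X_1$.
Hence $[u_2,v_1]=0$, and (\ref{green}) gives
$$
[\widehat u,\widehat v]
=[\widehat u,v_1]+[u_2,\widehat v]-[u_2,v_1]=O(\tau^{M+2-J}).
$$
On the other hand, (\ref{green}) on $X_1$ gives
\begin{align*}
-[\widehat u,\widehat v]
&=\int_{\mathcal U}\frac{b_1-b_2}{y}\,\widehat u\,\widehat v\,dx\,dy
+O(\tau^{2-J})\\
&=\tau^{-m}\int\beta\eta^2dx\int_0^\infty t^{m-1}\mathcal K^2dt
+O(\tau^{-m-1})+O(\tau^{2-J}).
\end{align*}
The last integral is finite and positive. For $J>M+m+2$ the two formulas
are incompatible as $\tau\to+\infty$. $\blacksquare$

\medskip

The solutions (\ref{series}) need not belong to $\mathcal A$. The next
proposition shows that the scattering matrix controls them all the same.

\begin{proposition}\label{transfer}
For every tempered solution $u_1$ of $P_1u_1=0$ in $X_1$ there is a
tempered solution $u_2$ of $P_2u_2=0$ in $X_2$ such that $u_1-u_2$ is
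flat in $\mathcal U$.
\end{proposition}

{\bf Proof.} By Proposition \ref{jets}, $f=P_2(\chi u_1)$ is smooth and
flat on $X_2$. Let $w\in\mathcal A$ solve $P_2w=f$, $w^-=0$. Take
$f_0\in C^\infty(\partial X)$, and let $v_j\in\mathcal A$ solve
$P_jv_j=0$, $v_j^-=f_0$. Then $v_1^+=v_2^+$, and
$L_1(v_1-v_2)=(L_2-L_1)v_2$ is flat. Hence $v_1-v_2$ is flat by
Proposition \ref{direct} A).

We apply Green's formula in $X_2\setminus\{y<\epsilon\}$ and in
$X_1\setminus\{y<\epsilon\}$. Since $u_1,v_1,v_2$ are tempered, every
boundary term with a flat factor disappears in the limit. Therefore
\begin{align*}
(2s-1)\int_{\partial X}w^+f_0\,dx&=\int_{X_2}fv_2\,dA_2
=\lim_{\epsilon\to0}\int_{y=\epsilon}
(v_2\partial_yu_1-u_1\partial_yv_2)\,dx\\
&=\lim_{\epsilon\to0}\int_{y=\epsilon}
(v_1\partial_yu_1-u_1\partial_yv_1)\,dx=0 .
\end{align*}
Thus $w^+=0$, so $w$ is flat, and $u_2=\chi u_1-w$ is the required
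solution. $\blacksquare$

\medskip

Next we remove the potentials from the data.

\begin{proposition}\label{harmonic}
Let $\varphi_j\in C^\infty(\overline X_j)$ be real harmonic functions
with $\varphi_1=\varphi_2$ on $\partial X$. Then
$\partial_y\varphi_1=\partial_y\varphi_2$ on $\partial X$.
\end{proposition}

{\bf Proof.} Suppose that the derivatives differ at $x_0\in\partial X$.
After changing both signs if necessary, we have
\begin{equation}\label{gap}
\varphi_1-\varphi_2\ge cy\quad\mbox{in }\mathcal O,\qquad c>0,
\end{equation}
where $\mathcal O$ is a small neighborhood of $x_0$ in $\mathcal U$. Let
$\theta$ be a smooth function supported in $\mathcal O$ and equal to $1$
near $x_0$. Take a harmonic function $\psi\in C^\infty(\overline X_1)$
whose boundary values attain their maximum only at $x_0$. By the maximum
principle we may add a constant and rescale so that $\psi\le0$ on
$\supp\nabla\theta$ and $\psi(x_0)>1$. Fix a small closed coordinate
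disc $B\subset\mathcal O\cap X_1$ on which $\theta=1$ and $\psi\ge1$.

We claim that for some $N$, independent of $\tau\ge1$, there are
tempered solutions $u_1$ of $P_1u_1=0$ with
\begin{equation}\label{peak}
\|u_1\|_{N,\tau\varphi_1}\le C,\qquad
\|e^{-\tau\varphi_1}u_1\|_{L^2(B)}\ge C^{-1}.
\end{equation}
Let $z_0$ be the value of $z$ at the center of $B$. By (\ref{sub}) there
is a quadratic polynomial $H(z)$ such that
$$
-\log\rho_1=\re H+c'|z-z_0|^2+O(|z-z_0|^3),\qquad c'>0.
$$
We shrink $B$ so that $\rho_1|e^H|$ attains its maximum over $B$ only at
the center. Put $a=\theta_0e^{NH}$, where $\theta_0$ is smooth,
supported inside $B$ and equal to $1$ near the center. For large $N$ we
have $\|\db a\|_{N+1,0}\le\|a\|_{N,0}$. Let $\Psi$ be holomorphic in $B$
with $\re\Psi=\varphi_1$. With the weight $\tau\varphi_1$ we define
$$
u_0=ae^{\tau\Psi}-\mathcal R_N(e^{\tau\Psi}\db a).
$$
This function is holomorphic in $X_1$. Let $u_1$ be the corresponding
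solution (\ref{series}). By (\ref{R}) and Proposition \ref{cgo} A),
$$
\|u_1-ae^{\tau\Psi}\|_{N,\tau\varphi_1}\le CN^{-1/2}\|a\|_{N,0}
\le\tfrac12\|a\|_{N,0}
$$
if $N$ is large. Since
$\|ae^{\tau\Psi}\|_{N,\tau\varphi_1}=\|a\|_{N,0}$, this proves
(\ref{peak}). We fix such an $N$, larger than $N_0$ for both surfaces.
From now on constants may depend on $N$, but not on $\tau$.

Let $u_2$ be given by Proposition \ref{transfer}, and put
$\chi_\tau=\chi(\tau y)$. The function $w=u_2-\chi_\tau u_1$ is flat on
$X_2$, and
$$
L_2w=-[L_2,\chi_\tau]u_1-\chi_\tau(L_2-L_1)u_1 .
$$
Thus $P_2w$ is supported in $\{y\le\delta/\tau\}$, where
$\tau|\varphi_1-\varphi_2|\le C$. The commutator is bounded by
$C(\tau^2|u_1|+\tau|\nabla u_1|)$, and on its support $y$ is comparable
to $1/\tau$. The operator $L_2-L_1$ has flat coefficients. Hence
(\ref{interior}) and (\ref{peak}) give
$\|P_2w\|_{-N,\tau\varphi_2}\le C\tau^d$ with $d=2N+3$. By (\ref{C2}),
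\begin{equation}\label{u2}
\|w\|_{-N,\tau\varphi_2}+\|\nabla w\|_{-N,\tau\varphi_2}
+\|u_2\|_{N,\tau\varphi_2}\le C\tau^d .
\end{equation}

In $\mathcal O$ consider the flat function
$W=u_1-u_2=(1-\chi_\tau)u_1-w$. From (\ref{interior}) and
(\ref{gap})--(\ref{u2}) we obtain
\begin{equation}\label{W1}
\|1_{\mathcal O}W\|_{-N,\tau\varphi_1}
+\|1_{\mathcal O}\nabla W\|_{-N,\tau\varphi_1}\le C\tau^d .
\end{equation}
Furthermore $L_1W=(L_2-L_1)u_2$. So Proposition \ref{jets},
(\ref{interior}), (\ref{gap}) and (\ref{u2}) give, for every $l$,
\begin{equation}\label{W2}
\|1_{\mathcal O}P_1W\|_{-N,\tau\varphi_1}
\le C_l\,\tau^{d+2}\sup_{y>0}y^le^{-c\tau y}\le C_l'\,\tau^{d+2-l}.
\end{equation}

We apply (\ref{C2}) on $X_1$ to $\theta W$ with the harmonic function
$$
\varphi=\tau\varphi_1-(d+1)(\log\tau)\psi .
$$
The additional weight $\tau^{(d+1)\psi}$ is at least $\tau^{d+1}$ on
$B$, at most $1$ on $\supp\nabla\theta$, and bounded by a fixed power of
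$\tau$ everywhere. By (\ref{W1}) and (\ref{W2}) with large $l$,
$$
\tau^{d+1}\|e^{-\tau\varphi_1}W\|_{L^2(B)}\le C\tau^d .
$$
By (\ref{gap}) and (\ref{u2}), the norm
$\|e^{-\tau\varphi_1}u_2\|_{L^2(B)}$ is exponentially small. Since
$u_1=W+u_2$, we contradict (\ref{peak}) as $\tau\to+\infty$.
$\blacksquare$

\medskip

We now use a result of Lassas and Uhlmann; see also Belishev \cite{Be}
and Henkin and Michel \cite{HM}.

\begin{theorem}\label{LU} {\rm(\cite{LU})}
Let two compact connected orientable smooth Riemannian surfaces have the
same boundary and induce the same metric on it. If their
Dirichlet-to-Neumann maps for harmonic functions coincide, then there is
a conformal diffeomorphism between them which is the identity on the
boundary.
\end{theorem}

On $\partial X$, the vector $\partial_y$ is the inner unit normal for
both metrics $y^2g_j$. Thus Proposition \ref{harmonic} and Theorem
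\ref{LU} give a diffeomorphism $\kappa$ with
$\kappa^*g_2=e^{2\omega}g_1$. Both metrics are asymptotically
hyperbolic, so $\omega|_{\partial X}=0$. In case B) of Theorem
\ref{main} we simply take the identity for $\kappa$.

We pull back $g_2$ and $V_2$ by $\kappa$, which does not change the
scattering matrix. We then have one Riemann surface $X$, and we choose
the same $z$, $\rho$ and $(x,y)$ for both equations. It remains to prove
that
$$
Q=q_1-q_2
$$
vanishes. By Proposition \ref{jets}, applied in these coordinates, $Q$
is flat. In particular $\rho^{-n}Q\in L^2(X)$ for all $n$.

Let $u_1$ and $v$ be tempered solutions of $P_1u_1=0$ and $P_2v=0$, and
let $u_2$ be given by Proposition \ref{transfer}. Then
$P_2(u_2-u_1)=Qu_1$ and $u_2-u_1$ is flat. Integration by parts gives
\begin{equation}\label{orth}
\int_XQu_1v\,dA=0 .
\end{equation}

For $\zeta=\zeta_1+i\zeta_2\in\mathbb C$ we introduce the quadratic
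phase
$$
\Phi=(z-\zeta)^2,\qquad
e_{\tau,\zeta}=e^{\tau(\Phi-\overline\Phi)}
=e^{4i\tau(z_1-\zeta_1)(z_2-\zeta_2)}.
$$
Since $z$ need not be injective, $\Phi$ may have several critical
points, and some of them may lie on $\partial X$. The estimates in the
mean with respect to $\zeta$ are not affected by this. For $f\in L^2(X)$
we set
$$
z_*f(\zeta)=\sum_{o\in X,\ z(o)=\zeta}f(o).
$$
The number of terms is bounded, and $z_*f\in L^2(\mathbb C)$.

Part A) of the next proposition is the $L^2$ argument of \cite{IY},
written with a Fourier multiplier as in \cite{AFR,BIY}. Part B) is an
averaged estimate of the kind introduced by Haberman and Tataru
\cite{HT}.

\begin{proposition}\label{average}
Let $f\in L^2(X)$.
\newline
{\bf A)} As $\tau\to+\infty$, the function
$\zeta\mapsto\frac{2\tau}\pi\int_Xfe_{\tau,\zeta}\,dA$ converges to
$z_*f$ in $L^2(\mathbb C)$.
\newline
{\bf B)} For $R>0$ and $\tau\ge2$,
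$$
\int_{|\zeta|<R}\|fe_{\tau,\zeta}\|^2_{H^{-1}(X)}\,d\zeta_1d\zeta_2
\le C(R)\frac{\log\tau}{\tau^2}\|f\|_{L^2(X)}^2 .
$$
\end{proposition}

{\bf Proof.} We cover $\overline X$ by finitely many open subsets of
$\widetilde X$ on which $z$ is injective and use a partition of unity.
Functions in $H^1_0(X)$ extend by zero to $\widetilde X$. It therefore
suffices to prove both statements with $\mathbb C$ in place of $X$, for
compactly supported $f\in L^2(\mathbb C)$.

The convolution with $\frac{2\tau}{\pi}e^{4i\tau z_1z_2}$ is the Fourier
multiplier $e^{-i\xi_1\xi_2/(4\tau)}$. It has modulus one and tends to
$1$ pointwise, so A) follows from Plancherel's theorem.

Up to a constant of modulus one, $e_{\tau,\zeta}$ equals
$e_{\tau,0}\,e^{-4i\tau(z_1\zeta_2+z_2\zeta_1)}$. Let $\mathcal F_\tau$
be the unitary Fourier transform of $fe_{\tau,0}$. Then
$\|\mathcal F_\tau\|_{L^2}=\|f\|_{L^2}$ and
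$$
\|fe_{\tau,\zeta}\|^2_{H^{-1}(\mathbb C)}
=\int_{\mathbb R^2}
\frac{|\mathcal F_\tau(\xi)|^2}{1+|\xi-4\tau(\zeta_2,\zeta_1)|^2}\,d\xi .
$$
The integral of $(1+|\xi-4\tau(\zeta_2,\zeta_1)|^2)^{-1}$ over
$|\zeta|<R$ is largest for $\xi=0$, where it is at most
$C(R)\tau^{-2}\log\tau$. This proves B). $\blacksquare$

\medskip

Fix $N$ so large that Proposition \ref{cgo} applies to $q_1$ and $q_2$,
and let $a$ be holomorphic in $\widetilde X$. We use Proposition
\ref{cgo} B) for $q_1$ with $\Psi=\tau\Phi$, and for $q_2$ with
$\Psi=-\tau\Phi$ and amplitude $1$. Since $q_2$ is real, we may
conjugate the second solution. We obtain tempered solutions
$$
u_1=e^{\tau\Phi}(a+r_1),\qquad v=e^{-\tau\overline\Phi}(1+r_2)
$$
with $\rho^{N+1}r_j\in H^1_0(X)$ and
\begin{equation}\label{rem}
\|\rho^{N+1}r_j\|_{H^1}\le C\|f_je_{\tau,\zeta}\|_{H^{-1}},\qquad
f_1=\rho^{N+1}q_1a,\quad f_2=\rho^{N+1}q_2 .
\end{equation}
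Here $C$ is independent of $\tau$ and $\zeta$. We also set
$f_3=\rho^{-N-1}Q$ and $f_4=\rho^{-N-1}Qa$. All four functions $f_j$
belong to $L^2(X)$. By (\ref{orth}),
\begin{align*}
\Big|\int_XQa\,e_{\tau,\zeta}\,dA\Big|
&=\Big|\int_XQe_{\tau,\zeta}(r_1+ar_2+r_1r_2)\,dA\Big|\\
&\le\|f_3e_{\tau,\zeta}\|_{H^{-1}}\|\rho^{N+1}r_1\|_{H^1}
+\|f_4e_{\tau,\zeta}\|_{H^{-1}}\|\rho^{N+1}r_2\|_{H^1}\\
&\quad+\|\rho^{-2N-2}Q\|_{L^2}\|\rho^{N+1}r_1\|_{L^4}
\|\rho^{N+1}r_2\|_{L^4}.
\end{align*}
By (\ref{rem}) and the Sobolev embedding, the right-hand side is at most
$C\sum_{j=1}^4\|f_je_{\tau,\zeta}\|_{H^{-1}}^2$. Proposition
\ref{average} B) gives, for every $R$,
$$
\int_{|\zeta|<R}\Big|\tau\int_XQa\,e_{\tau,\zeta}\,dA\Big|
\,d\zeta_1d\zeta_2\le C\,\frac{\log\tau}{\tau}\to0
\quad\mbox{as }\tau\to+\infty .
$$
Comparing this with Proposition \ref{average} A), we find that
\begin{equation}\label{fibre}
\sum_{o\in X,\ z(o)=\zeta}Q(o)a(o)=0\quad\mbox{for almost all }\zeta .
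\end{equation}

The space of holomorphic functions on $\widetilde X$ is separable for
locally uniform convergence. Hence the exceptional null set in
(\ref{fibre}) can be chosen independently of $a$. On an open Riemann
surface a holomorphic function can be prescribed arbitrarily on a finite
set (\cite{Fo}, \S26). So $Q$ vanishes on almost every fibre of $z$.
Since $z$ is a local diffeomorphism, $Q=0$ almost everywhere in $X$.

The equality $q_1=q_2$ is the second relation in (\ref{gauge}). If both
potentials vanish, it reads $\lambda=e^{2\omega}\lambda$, so $\omega=0$
and A) holds. In case B), $\kappa$ is the identity and $\omega=0$, so
$V_1=V_2$. $\square$

\end{document}
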